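\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\parskip \medskipamount
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\def\P{\mathbb{P}}
\def\E{\mathbb{E}}
\def\R{\mathbb{R}}
\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}
\newcommand{\1}{\mathbf{1}}
\newcommand{\tmix}{t_{\mathrm{mix}}}
\newcommand{\tunif}{t_{\mathrm{unif}}}
\newcommand{\trel}{t_{\mathrm{rel}}}
\newcommand{\thit}{t_{\mathrm{hit}}}
\newcommand{\tl}{t_{\mathrm{L}}}
\newcommand{\pimin}{\pi_{\min}}
\newcommand{\act}{\mathcal{A}}
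\newcommand{\til}{\widetilde}

\begin{document}
\title{\bf Heat kernels are robust on the logarithmic scale}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study reversible continuous time Markov chains on a finite or countable state space. We show that if every conductance is changed by a factor of at most $K$, then the logarithm of every entry of the heat kernel changes by a factor of at most $K$, at every time. No assumption is made on the geometry, and the constant is optimal. We also prove that on graphs of bounded degree the logarithm of the heat kernel is, pointwise and up to constants, invariant under rough isometries. Finally we determine how much mixing times can change when the conductances change by a factor $1+\epsilon$. The worst case ratio is of order $1+\epsilon^2\log(1/\pimin)$ for total variation mixing, and of order $1+\log\log(e/\pimin)/\log(2/\epsilon)$ for uniform mixing.
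\newline
MSC 2020 \emph{subject classifications.} Primary 60J27; secondary 60J35, 05C81.
\end{abstract}

\section{Introduction}

A standard way to study a reversible Markov chain is to change its conductances by a bounded factor, or its graph by a rough isometry, until it becomes tractable. Eigenvalues and effective resistances change in a controlled way under these operations. Mixing times do not, and as far as we know individual transition probabilities have been compared only under regularity assumptions. In this paper we compare the transition probabilities of arbitrary networks (Theorems~\ref{thm:power} and~\ref{thm:rough}), and we find the exact extent to which mixing times fail to be robust (Theorem~\ref{thm:mixing}).

A \textbf{network} consists of a finite or countable set $V$, a measure $m:V\to(0,\infty)$ and symmetric conductances $c(x,y)\geq 0$ with $\sum_y c(x,y)<\infty$ for all $x$. We assume that $|V|\geq 2$ and that the graph of positive conductances is connected. Let $(X_t)_{t\geq 0}$ be the chain that jumps from $x$ to $y$ at rate $c(x,y)/m(x)$, killed if it explodes. Every irreducible reversible chain has this form. We write $P_t(x,y)=\P_x(X_t=y)$ and define the \textbf{heat kernel} in its symmetric normalization,
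\[
q_t(x,y)=\sqrt{\frac{m(x)}{m(y)}}\,P_t(x,y)=\sqrt{P_t(x,y)P_t(y,x)}\in[0,1].
\]
When $m$ is constant this is just the transition probability.

Let $K\geq 1$. A \textbf{$K$-perturbation} is a network with the same $V$ and $m$ and with conductances satisfying
\[
K^{-1}c(x,y)\leq c'(x,y)\leq Kc(x,y)\quad\text{for all } x,y.
\]
Quantities with a prime always refer to the second network.

\begin{theorem}\label{thm:power}
For every network, every $K$-perturbation, all $x,y\in V$ and all $t\geq0$,
\[
q_t(x,y)^{K}\leq q_t'(x,y)\leq q_t(x,y)^{1/K}.
\]
\end{theorem}

\begin{remark}
The exponents are optimal, as one sees by taking $c'=K^{\pm1}c$, $x=y$ and $t\to0$. The power cannot be replaced by a multiplicative constant, even if time is rescaled (Remark~\ref{rem:nolinear}). A bounded change of $m$ is covered by Lemma~\ref{lem:measure}. When $c'$ is a multiple of $c$, one of the two inequalities is the continuous time analogue of a theorem of Sa\u{g}lam~\cite{Saglam} on powers of nonnegative symmetric matrices.
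\end{remark}

Next we allow the graph itself to change. For a connected graph $G$ with graph distance $d$, let $p_t(x,y)$ be the transition probability of the walk that crosses each edge at rate $1$. A map $\phi:G\to G'$ is a \textbf{rough isometry} with constant $A\geq1$ if every vertex of $G'$ is within distance $A$ of the image of $\phi$ and
\[
A^{-1}d(x,y)-A\leq d'(\phi(x),\phi(y))\leq A\,d(x,y)+A\quad\text{for all }x,y.
\]

\begin{theorem}\label{thm:rough}
For all $\Delta$ and $A$ there is a constant $C$ with the following property. If $G$ and $G'$ have degrees at most $\Delta$ and $\phi:G\to G'$ is a rough isometry with constant $A$, then for all $x,y\in G$ and all $t\geq 1$,
\[
C^{-1}\log\frac{2}{p_t(x,y)}\leq \log\frac{2}{p'_t(\phi(x),\phi(y))}\leq C\log\frac{2}{p_t(x,y)}.
\]
\end{theorem}

\begin{remark}
Earlier stability theorems are of three kinds. Bounds on $\sup_x p_t(x,x)$ are stable through Nash inequalities \cite{CKS}. The return probability on a Cayley graph is stable by a theorem of Pittet and Saloff-Coste~\cite{PSC}, whose proof uses transitivity. Two-sided Gaussian and sub-Gaussian bounds are stable by the work of Delmotte~\cite{Delmotte} and of Barlow and Bass~\cite{BB}, and they require volume doubling and a Harnack inequality. Where these results apply they can be more precise than ours; for instance they preserve the exponent of a polynomial decay. Theorem~\ref{thm:rough} applies to every graph of bounded degree and every pair of vertices. Thus the property $p_t(o,o)=\exp(-t^{\alpha+o(1)})$ at a single vertex $o$ is always invariant for $\alpha>0$, and on any finitely generated group the order of $\log(2/p_t(e,g))$ does not depend on the generators, uniformly in $g$ and $t\geq1$. Two further consequences are given in Section~\ref{sec:appl}.
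\end{remark}

We now turn to mixing. Let $V$ be finite, let $\pi=m/m(V)$ be the stationary distribution and put
\[
H=\log(1/\pimin),\qquad\text{where }\pimin=\min_x\pi(x).
\]
Writing $\|\cdot\|$ for total variation distance, the total variation and uniform mixing times are
\begin{align*}
\tmix&=\inf\Big\{t\geq0:\max_x\|P_t(x,\cdot)-\pi\|\leq\tfrac14\Big\},\\
\tunif&=\inf\Big\{t\geq0:\max_{x,y}\Big|\frac{P_t(x,y)}{\pi(y)}-1\Big|\leq\tfrac12\Big\}.
\end{align*}
Peres and Sousi~\cite{PS} proved that $\tmix$ is equivalent to the maximal hitting time of large sets, and deduced that on trees a bounded perturbation changes it by a bounded factor. The next theorem says how large the change can be in general.

\begin{theorem}\label{thm:mixing}
There is a universal constant $C$ so that for every finite network, every $\epsilon\in(0,1]$ and every $(1+\epsilon)$-perturbation,
\begin{align}
\tmix'&\leq C\,(1+\epsilon^2H)\,\tmix,\label{eq:tv}\\
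\tunif'&\leq C\Big(1+\frac{\log(1+H)}{\log(2/\epsilon)}\Big)\tunif.\label{eq:unif}
\end{align}
Both bounds are optimal. Namely, for each of them and every $\epsilon\in(0,1]$ there are networks with $H$ arbitrarily large and $(1+\epsilon)$-perturbations for which the opposite inequality holds with $C^{-1}$ in place of $C$.
\end{theorem}

\begin{remark}
Ding and Peres~\cite{DP} first showed that $\tmix$ is not robust. For $\epsilon$ of order $1$ the bounds \eqref{eq:tv} and \eqref{eq:unif} follow from the robustness of the spectral gap and of the log-Sobolev constant \cite{DSC}, and they were shown to be attained by Hermon and Peres~\cite{HP} and by Hermon~\cite{Hermon} respectively. Examples in which perturbations with $\epsilon\to0$ change the order of $\tmix$ appear in \cite{HP} and in Hermon and Kozma~\cite{HK}. Theorem~\ref{thm:mixing} locates the thresholds. The order of $\tmix$ is preserved in every network exactly when $\epsilon=O(H^{-1/2})$. The order of $\tunif$ is preserved in every network exactly when $\epsilon=O(H^{-\delta})$ for some $\delta>0$.
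\end{remark}

Below the first threshold the law of the chain is essentially unchanged at all times.

\begin{theorem}\label{thm:profile}
For every finite network, every $\epsilon>0$ and every $(1+\epsilon)$-perturbation,
\[
\sup_{t\geq0}\max_x\|P'_t(x,\cdot)-P_t(x,\cdot)\|\leq\epsilon\sqrt{H/8}.
\]
\end{theorem}

In particular, along a sequence with $\epsilon^2H\to0$, the occurrence of cutoff, its window and its profile are all preserved. The bound does not involve the mixing time, which may be exponentially large in $H$. This is in contrast with bounds for general, not necessarily reversible, perturbations such as \cite{Mitrophanov}.

\section{Preliminaries and further comparisons}\label{sec:prel}

In this section we state the inequality on which Theorems~\ref{thm:power}, \ref{thm:mixing} and~\ref{thm:profile} rest. We then deduce Theorem~\ref{thm:power} and two comparisons that are needed later.

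We write $\langle f,g\rangle=\sum_x m(x)f(x)g(x)$ and $e_x=\1_{x}/\sqrt{m(x)}$, so that $q_t(x,y)=\langle e_x,P_te_y\rangle$. For a finite set $W\subseteq V$, let $P_t^W$ be the semigroup of the chain killed when it leaves $W$, and let $q^W_t$ be its heat kernel. The function $u=P_t^Wf$ vanishes outside $W$ and solves the heat equation
\begin{align}\label{eq:heat}
m(x)\,\partial_tu(x)=\sum_y c(x,y)\big(u(y)-u(x)\big)
\end{align}
at the points of $W$. As $W$ increases to $V$, the kernel $q_t^W$ increases to $q_t$.

Given $K\geq 1$ and $a>0$ we define
\begin{align}\label{eq:b}
\kappa=\frac{(K+1)^2}{4K}\qquad\text{and}\qquad b=\frac{a}{\kappa+(\kappa-1)a}.
\end{align}
Thus $0<b\leq a$ and $1+1/b=\kappa(1+1/a)$.

\begin{proposition}\label{prop:key}
For every $K$-perturbation, every $a>0$, every finite $W\subseteq V$, every $f:W\to(0,\infty)$ and all $t\geq0$,
\[
\sum_{x\in W}m(x)\,\frac{\big(P'^{\,W}_tf(x)\big)^{1+a}}{\big(P^W_tf(x)\big)^{b}}\leq\sum_{x\in W}m(x)f(x)^{1+a-b}.
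\]
\end{proposition}

We prove this in Section~\ref{sec:key}. When we apply it to a function $f$ that has zeros, we mean that it is applied to $f+\eta$ and that $\eta\to0$ in the resulting inequality.

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:power}}]
We may assume $K>1$. Take $a=(K+1)/(K-1)$. Then $b=2/(K-1)$, and so
\[
a-b=1\qquad\text{and}\qquad\frac{b}{1+a}=\frac1K.
\]
Let $f>0$ and $g\geq0$ be functions on a finite set $W$, and put $u=P_t^Wf$ and $v=P'^{\,W}_tf$. Since $1+b+1=1+a$, we can write
\[
gv=\big(v^{1+a}u^{-b}\big)^{\frac1{1+a}}\,(gu)^{\frac b{1+a}}\,(g^2)^{\frac1{1+a}},
\]
where the three outer exponents add up to $1$. H\"older's inequality and Proposition~\ref{prop:key} give
\[
\langle g,P'^{\,W}_tf\rangle\leq\langle f,f\rangle^{\frac1{1+a}}\,\langle g,P^W_tf\rangle^{\frac1K}\,\langle g,g\rangle^{\frac1{1+a}}.
\]
Taking $g=e_x$ and $f=e_y$ and letting $W$ increase to $V$, we obtain $q'_t(x,y)\leq q_t(x,y)^{1/K}$. The other inequality follows by exchanging the two networks.
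\end{proof}

Multiplying all conductances by a constant is the same as rescaling time. Hence Theorem~\ref{thm:power} contains the following statement.

\begin{corollary}\label{cor:time}
If $t/K\leq s\leq Kt$, then $q_t(x,y)^K\leq q_s(x,y)\leq q_t(x,y)^{1/K}$ for all $x,y$.
\end{corollary}

\begin{lemma}\label{lem:measure}
Let $\til q$ be the heat kernel of the network with the same conductances and with a measure $\til m$ satisfying $m/K\leq\til m\leq Km$. Then for all $x,y$ and all $t>0$,
\[
\til q_t(x,y)\leq\sqrt2\,K\,q_t(x,y)^{1/(4K)}.
\]
\end{lemma}

\begin{proof}[\textbf{Proof}]
The second chain can be realized as $\til X_s=X_{\sigma(s)}$, where $\sigma$ is the inverse of $r\mapsto\int_0^r(\til m/m)(X_u)\,du$. Since $s/K\leq\sigma(s)\leq Ks$, a change of variables gives
\[
\frac1{\til m(y)}\int_t^{2t}\1(\til X_s=y)\,ds\leq\frac1{m(y)}\int_{t/K}^{2Kt}\1(X_r=y)\,dr.
\]
We take expectations starting from $x$ and use $\til m(x)\til m(y)\leq K^2m(x)m(y)$ to get
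\[
\int_t^{2t}\til q_s(x,y)\,ds\leq K\int_{t/K}^{2Kt}q_r(x,y)\,dr.
\]
By Corollary~\ref{cor:time} the left side is at least $t\,\til q_t(x,y)^2$ and the right side is at most $2K^2t\,q_t(x,y)^{1/(2K)}$.
\end{proof}

In particular, Theorem~\ref{thm:rough} remains true for the walk that jumps at total rate $1$.

\section{A monotone quantity for two heat flows}\label{sec:key}

\begin{proof}[\textbf{Proof of Proposition~\ref{prop:key}}]
Let $u=P_t^Wf$ and $v=P'^{\,W}_tf$. Both functions are positive on $W$. Define
\[
F(v,u)=v^{1+a}u^{-b}\qquad\text{and}\qquad\Phi(t)=\sum_{x\in W}m(x)F(v(x),u(x)).
\]
Since $\Phi(0)$ is the right side of the desired inequality, it suffices to show that $\Phi$ is nonincreasing. We write $F(x)$, $F_v(x)$ and $F_u(x)$ for the values of $F$ and of its partial derivatives at $(v(x),u(x))$. By \eqref{eq:heat} and summation by parts,
\begin{align}\label{eq:derivative}
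-\frac{d\Phi}{dt}=\sum_{\{x,y\}\subseteq W}D_{xy}+\sum_{x\in W,\,y\notin W}F(x)\big((1+a)c'(x,y)-b\,c(x,y)\big),
\end{align}
where
\begin{align*}
D_{xy}={}&c'(x,y)\big(v(y)-v(x)\big)\big(F_v(y)-F_v(x)\big)\\
&+c(x,y)\big(u(y)-u(x)\big)\big(F_u(y)-F_u(x)\big).
\end{align*}

Fix an edge $\{x,y\}\subseteq W$ and abbreviate its two conductances to $c$ and $c'$. For $0\leq s\leq1$ let $(v_s,u_s)$ move linearly from $(v(x),u(x))$ to $(v(y),u(y))$, and put
\[
\xi_s=\frac{v(y)-v(x)}{v_s}\qquad\text{and}\qquad\eta_s=\frac{u(y)-u(x)}{u_s}.
\]
The second derivatives of $F$ are
\[
F_{vv}=\frac{a(1+a)F}{v^2},\qquad F_{uv}=-\frac{b(1+a)F}{uv},\qquad F_{uu}=\frac{b(1+b)F}{u^2}.
\]
Integrating them along the segment gives
\[
D_{xy}=\int_0^1F(v_s,u_s)\Big[c'a(1+a)\,\xi_s^2-(c+c')\,b(1+a)\,\xi_s\eta_s+c\,b(1+b)\,\eta_s^2\Big]\,ds.
\]
The quadratic form in brackets is nonnegative if and only if
\[
\frac{(c+c')^2}{4cc'}\Big(1+\frac1a\Big)\leq1+\frac1b.
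\]
This holds by \eqref{eq:b}, because $K^{-1}\leq c'/c\leq K$ implies $(c+c')^2/(4cc')\leq\kappa$. Hence $D_{xy}\geq0$.

It remains to consider the second sum in \eqref{eq:derivative}. By the arithmetic--geometric mean inequality,
\[
\frac{1+a}{b}=2\kappa-1+(\kappa-1)a+\frac\kappa a\geq2\kappa-1+2\sqrt{\kappa(\kappa-1)}=K.
\]
Therefore $(1+a)c'\geq bKc'\geq bc$, and this sum is nonnegative as well.
\end{proof}

\begin{remark}
Following a power function along two different semigroups is in the spirit of the heat flow method of Carbonaro and Dragi\v{c}evi\'c~\cite{CD} for bilinear estimates. The limit $a\to0$, which we use for Theorem~\ref{thm:profile}, is a discrete relative of the entropy inequality of Bogachev, R\"ockner and Shaposhnikov~\cite{BRS} for Fokker--Planck equations.
\end{remark}

\section{An extremal characterization of the heat kernel}\label{sec:extremal}

A rough isometry can create and destroy edges, so the edge by edge argument of Section~\ref{sec:key} does not apply to it. We use instead a formula for $\log(1/q_t)$ as a minimal action. It is a discrete version of the time symmetric formulation of Schr\"odinger's problem \cite{CGP,GLR}, and the hyperbolic cosine in it is familiar from large deviations for jump processes \cite{MPR}. We give a complete proof.

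For $g\geq0$ and $J\in\R$ let
\[
\Lambda(g,J)=\sup_{\zeta\in\R}\big\{J\zeta-2g(\cosh\zeta-1)\big\}.
\]
For a function $h\geq0$, an antisymmetric function $J$ on $V\times V$ and an edge $e=\{x,y\}$, we define
\[
\ell_e(h,J)=c(x,y)\Big(\sqrt{h(x)}-\sqrt{h(y)}\Big)^2+\Lambda\Big(c(x,y)\sqrt{h(x)h(y)},\,J(x,y)\Big).
\]

\begin{definition}
A \textbf{path} of duration $t$ on a finite set $W$ is a pair $(h_s,J_s)$ with the following properties. The function $h_s\geq0$ is continuous in $s\in[0,t]$, vanishes outside $W$ and satisfies $\langle h_s,1\rangle=1$. For $0<s<t$ it is positive on $W$, the function $J_s$ is antisymmetric, continuous in $s$ and supported on edges with both ends in $W$, and
\begin{align}\label{eq:continuity}
m(x)\,\partial_sh_s(x)=-\sum_yJ_s(x,y).
\end{align}
The path goes \textbf{from $x$ to $y$} if $h_0=e_x^2$ and $h_t=e_y^2$. Its \textbf{action} is
\[
\act(h,J)=\int_0^t\sum_e\ell_e(h_s,J_s)\,ds.
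\]
\end{definition}

\begin{lemma}\label{lem:action}
Let $(h,J)$ be a path on $W$. For $0<s<t$, let $v_s$ be a bounded nonnegative function on $V$ which is positive on $W$ and solves \eqref{eq:heat} at the points of $W$. Put
\[
\Psi(s)=\sum_{x\in W}m(x)h_s(x)\log\frac{v_s(x)}{\sqrt{h_s(x)}}.
\]
Then
\[
\frac{d\Psi}{ds}\geq-\sum_e\ell_e(h_s,J_s).
\]
Equality holds if $v_s$ vanishes outside $W$ and, for all $x,y\in W$,
\begin{align}\label{eq:equality}
J_s(x,y)=c(x,y)\Big(h_s(y)\frac{v_s(x)}{v_s(y)}-h_s(x)\frac{v_s(y)}{v_s(x)}\Big).
\end{align}
\end{lemma}

\begin{proof}[\textbf{Proof}]
We drop the subscript $s$. Since the total mass of $h$ is constant,
\[
\frac{d\Psi}{ds}=\sum_{x\in W}m(x)\,\partial_sh(x)\log\frac{v(x)}{\sqrt{h(x)}}+\sum_{x\in W}\sum_yc(x,y)h(x)\Big(\frac{v(y)}{v(x)}-1\Big).
\]
We substitute \eqref{eq:continuity} and collect the terms edge by edge. For $e=\{x,y\}\subseteq W$ put
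\[
g=c(x,y)\sqrt{h(x)h(y)}\qquad\text{and}\qquad\zeta=\log\frac{v(y)}{\sqrt{h(y)}}-\log\frac{v(x)}{\sqrt{h(x)}}.
\]
Then $c(x,y)h(x)v(y)/v(x)=ge^{\zeta}$ and $c(x,y)h(y)v(x)/v(y)=ge^{-\zeta}$. Hence $e$ contributes
\[
J(x,y)\,\zeta+2g(\cosh\zeta-1)-c(x,y)\Big(\sqrt{h(x)}-\sqrt{h(y)}\Big)^2.
\]
By the definition of $\Lambda$, with $-\zeta$ in place of $\zeta$, this is at least $-\ell_e(h,J)$. Equality holds when $J(x,y)=-2g\sinh\zeta$, which is \eqref{eq:equality}.

An edge $e=\{x,y\}$ with $x\in W$ and $y\notin W$ contributes
\[
c(x,y)h(x)\Big(\frac{v(y)}{v(x)}-1\Big)\geq-c(x,y)h(x)=-\ell_e(h,J),
\]
with equality if $v(y)=0$. For the remaining edges $\ell_e(h,J)=0$.
\end{proof}

\begin{proposition}\label{prop:extremal}
For every network, all $x,y$ and all $t>0$,
\[
\log\frac1{q_t(x,y)}=\inf\big\{\act(h,J):(h,J)\text{ is a path of duration $t$ from $x$ to $y$}\big\}.
\]
\end{proposition}

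\begin{proof}[\textbf{Proof}]
Let $(h,J)$ be a path from $x$ to $y$ on $W$. We apply Lemma~\ref{lem:action} with $v_s=P_s^W(e_x+\eta\1_W)$, where $\eta>0$. Then $\Psi$ is continuous on $[0,t]$, with $\Psi(0)\geq0$ and $\Psi(t)=\log\langle e_y,v_t\rangle$. Letting $\eta\to0$ gives
\[
\log q_t(x,y)\geq\log q_t^W(x,y)\geq-\act(h,J).
\]

For the other direction, let $W$ be a finite connected set containing $x$ and $y$. Put $v_s=P_s^We_x$, $w_s=P^W_{t-s}e_y$ and $Z=q_t^W(x,y)$, and define
\[
h_s=\frac{v_sw_s}{Z}\qquad\text{and}\qquad J_s(z,z')=\frac{c(z,z')}{Z}\big(v_s(z)w_s(z')-w_s(z)v_s(z')\big).
\]
By \eqref{eq:heat} this is a path from $x$ to $y$, and it satisfies \eqref{eq:equality}. As $s\to t$ we have $\Psi(s)\to\log Z$. As $s\to0$ we have $\Psi(s)\to0$. Indeed, the term at $x$ tends to $0$ because $v_s(x)$ and $\sqrt{h_s(x)}$ have the same positive limit. The other terms tend to $0$ because there $h_s\to0$, while $v_s$ is bounded and is at least a constant multiple of $h_s$. Hence $\act(h,J)=\log(1/Z)$ by Lemma~\ref{lem:action}, and we let $W$ increase to $V$.
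\end{proof}

We end this section with the properties of $\Lambda$ that we need. Being a supremum of linear functions of $(g,J)$, it is subadditive. It is nonincreasing in $g$, and it is even in $J$ and nondecreasing in $|J|$.

\begin{claim}\label{cl:lambda}
For all $\lambda\geq1$, $g\geq 0$, $0\leq\alpha\leq\beta$ and $J\in\R$,
\[
\Lambda(g/\lambda,J)\leq\lambda\,\Lambda(g,J)\qquad\text{and}\qquad\Lambda(\alpha^2,J)\leq2\Lambda(\alpha\beta,J)+(\beta-\alpha)^2.
\]
\end{claim}

\begin{proof}[\textbf{Proof}]
For the first inequality, replace $\zeta$ by $\lambda\zeta$ in the supremum and use $\cosh(\lambda\zeta)-1\geq\lambda^2(\cosh\zeta-1)$. For the second, fix $\zeta$ and put $r=\cosh(\zeta/2)-1\geq0$. Then $\cosh\zeta-1=2r^2+4r$ and $J\zeta\leq2\Lambda(\alpha\beta,J)+4\alpha\beta r$. Therefore
\[
J\zeta-2\alpha^2(\cosh\zeta-1)\leq2\Lambda(\alpha\beta,J)+4\alpha(\beta-\alpha)r-4\alpha^2r^2,
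\]
and the last two terms add up to at most $(\beta-\alpha)^2$.
\end{proof}

\section{Rough isometries}\label{sec:rough}

In this section $C$ and the constants implied by $\lesssim$, $\gtrsim$ and $\asymp$ depend only on $\Delta$ and $A$. The idea is to move a path from $G$ to $G'$ by local averaging, as is usually done for functions in the study of rough isometries \cite{Kanai}.

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:rough}}]
We may take $A$ to be an integer. We will show that if $x'$ and $y'$ are within distance $A$ of $\phi(x)$ and $\phi(y)$ respectively, then for all $t\geq1$
\begin{align}\label{eq:onesided}
\log\frac1{p'_t(x',y')}\leq C\log\frac1{p_t(x,y)}+C.
\end{align}
This gives the upper bound in the theorem. The lower bound follows by applying \eqref{eq:onesided} to a rough inverse of $\phi$.

For $z\in G$ let $B_z$ be the ball of radius $2A$ about $\phi(z)$, and let $R(z,\cdot)$ be the uniform distribution on $B_z$. Define a measure on $G'$ by
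\[
\til m(w)=\sum_zR(z,w).
\]
The balls $B_z$ have bounded size, they cover $G'$, and each vertex lies in a bounded number of them. Hence $\til m\asymp1$. We write $\til P$ and $\til q$ for the transition kernel and the heat kernel of $G'$ with unit conductances and measure $\til m$.

If $e=\{z,z'\}$ is an edge of $G$, then $B_z\cup B_{z'}$ is connected. Orient $e$ from $z$ to $z'$. Using a spanning tree of $B_z\cup B_{z'}$, we choose an antisymmetric function $\theta_e$, supported on edges within this set, such that
\[
|\theta_e|\leq1\qquad\text{and}\qquad\sum_{w'}\theta_e(w,w')=R(z,w)-R(z',w)\quad\text{for all }w.
\]

Let $(h,J)$ be a path of duration $t$ from $x$ to $y$ on a finite set $W\subseteq G$. We define
\[
\til h_s(w)=\frac1{\til m(w)}\sum_zh_s(z)R(z,w)\qquad\text{and}\qquad\til J_s=\sum_eJ_s(e)\,\theta_e.
\]
By \eqref{eq:continuity} and the choice of $\theta_e$, this is a path on $\bigcup_{z\in W}B_z$ in the new network. We claim that
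\begin{align}\label{eq:transfer}
\act(\til h,\til J)\lesssim\act(h,J).
\end{align}
To see this, fix $s\in(0,t)$ and an edge $e'=\{w,w'\}$ of $G'$. We bound the two terms of $\ell_{e'}(\til h,\til J)$ separately.

The numbers $\til h(w)$ and $\til h(w')$ are weighted averages of values of $h$ on a ball of bounded radius in $G$. Their square roots therefore lie between the minimum and the maximum of $\sqrt h$ on this ball. By the Cauchy--Schwarz inequality,
\[
\Big(\sqrt{\til h(w)}-\sqrt{\til h(w')}\Big)^2\lesssim\sum_e\ell_e(h,J),
\]
where the sum is over the edges of the ball. Each edge of $G$ occurs in this way for a bounded number of edges $e'$.

For the second term, let $N$ be the set of edges $e=\{z,z'\}\subseteq W$ with $w,w'\in B_z\cup B_{z'}$. This set has bounded size, and only its elements contribute to $\til J(e')$. For $e\in N$ put $\mu_e=\min\{h(z),h(z')\}$. Since $\til h\gtrsim h(z)$ on $B_z$, both $\til h(w)$ and $\til h(w')$ are at least a constant multiple of $\mu_e$. Hence
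\[
\sqrt{\til h(w)\til h(w')}\geq C^{-1}\sum_{e\in N}\mu_e.
\]
The monotonicity and subadditivity of $\Lambda$, followed by the two parts of Claim~\ref{cl:lambda}, give
\begin{align*}
\Lambda\Big(\sqrt{\til h(w)\til h(w')},\til J(e')\Big)&\leq\sum_{e\in N}\Lambda\big(\mu_e/C,J(e)\big)\\
&\leq C\sum_{e\in N}\Lambda\big(\mu_e,J(e)\big)\leq2C\sum_{e\in N}\ell_e(h,J).
\end{align*}
Again each edge of $G$ occurs for a bounded number of edges $e'$. Summing over $e'$ and integrating over $s$ proves \eqref{eq:transfer}.

We now apply Lemma~\ref{lem:action} to the path $(\til h,\til J)$ and the function
\[
v_s(w)=\til P_{s+1}(x',w)/\til m(w).
\]
The jump rates across the edges of $G'$ are of order $1$, so $\til P_1(w,w')\gtrsim1$ whenever $d'(w,w')\leq3A$. The function $\til h_0$ is supported on $B_x$, where $\til h_0\asymp1$ and $v_0\gtrsim1$. Thus $\Psi(0)\geq-C$, and by \eqref{eq:transfer}
\[
\Psi(t)\geq-C-C\act(h,J).
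\]
On the other hand, $\Psi(t)$ is the average of $\log\big(v_t/\sqrt{\til h_t}\big)$ over $B_y$, where $\til h_t\asymp1$. So some $w\in B_y$ satisfies $v_t(w)\gtrsim e^{-C\act(h,J)}$. Using one more unit of time to go from $w$ to $y'$, we get
\[
\til q_{t+2}(x',y')\gtrsim e^{-C\act(h,J)}.
\]
Optimizing over the path, Proposition~\ref{prop:extremal} gives $\til q_{t+2}(x',y')\gtrsim p_t(x,y)^C$. Since $t\geq1$, Corollary~\ref{cor:time} gives $\til q_t(x',y')\geq\til q_{t+2}(x',y')^3$. Finally Lemma~\ref{lem:measure} gives $p'_t(x',y')\gtrsim\til q_t(x',y')^{C}$, and \eqref{eq:onesided} follows.
\end{proof}

\section{Application to Green functions and subdiffusivity}\label{sec:appl}

Let $\Gamma(x,y)=\int_0^\infty p_t(x,y)\,dt$ be the Green function. The Green metric is defined by $\log(\Gamma(y,y)/\Gamma(x,y))$. On a nonamenable group it is comparable to the word metric. The following corollary shows that it is independent of the generators, up to additive and multiplicative constants, on every transient group.

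\begin{corollary}
Let $G$ and $G'$ be two transient Cayley graphs of the same finitely generated group. Then there are $C,\theta>0$ so that $\Gamma'(x,y)\leq C\,\Gamma(x,y)^\theta$ for all $x,y$.
\end{corollary}

\begin{proof}[\textbf{Proof}]
The walk makes no jump during a unit of time with probability at least $e^{-\Delta}$. Hence $p_t(x,y)\leq e^\Delta\Gamma(x,y)$ for all $t$, and $p'_t(x,y)\leq e^\Delta p'_1(x,y)$ for $t\leq1$. Theorem~\ref{thm:rough}, applied to the identity map, now gives
\[
\delta:=\sup_tp'_t(x,y)\lesssim\Gamma(x,y)^{1/C}.
\]
By Varopoulos' theorem, a transient Cayley graph satisfies $p'_t(x,y)\lesssim t^{-3/2}$; see \cite[Chapter~VI]{VSC}. Therefore $\Gamma'(x,y)\lesssim\int_0^\infty\min\{\delta,t^{-3/2}\}\,dt\lesssim\delta^{1/3}$.
\end{proof}

Our second application is that uniform subdiffusivity is invariant up to a logarithm on graphs of polynomial growth. Neither volume doubling nor a Harnack inequality is needed. Let $\tau(r)$ be the first time at which the walk is at distance $r$ from its starting point.

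\begin{corollary}
Let $G$ and $G'$ be roughly isometric graphs of bounded degree. Suppose that for some $\beta\geq2$ and $\delta,D>0$, every ball of radius $r\geq2$ in $G$ has at most $r^D$ vertices, and
\[
\P_x\big(\tau(r)\leq\delta r^\beta\big)\leq\tfrac12\quad\text{for all }x\in G\text{ and all integers }r\geq1.
\]
Then, uniformly in $x\in G'$ and $t\geq2$,
\[
\E'_x\,d'(x,X'_t)\lesssim t^{1/\beta}(\log t)^{1-1/\beta}.
\]
\end{corollary}

\begin{proof}[\textbf{Proof}]
Let $L$ be a large constant, and put $k=\lceil L\log t\rceil$ and $r=\lceil(4t/(\delta k))^{1/\beta}\rceil$. To reach distance $kr$, the walk on $G$ must make $k$ successive displacements of length $r$. Given the past, each of them takes longer than $\delta r^\beta$ with probability at least $1/2$. If at least $k/4$ of them do so, then the total time exceeds $t$. By Hoeffding's inequality,
\[
p_t(x,y)\leq e^{-k/8}\leq t^{-L/8}\quad\text{whenever }d(x,y)\geq kr.
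\]
Note that $kr\lesssim t^{1/\beta}(\log t)^{1-1/\beta}$. We apply Theorem~\ref{thm:rough} to a rough isometry from $G'$ to $G$. It gives $p'_t(x,y)\lesssim t^{-L/C}$ whenever $d'(x,y)\geq Ckr$, where $C$ does not depend on $L$.

A ball of radius $t^2$ in $G'$ has $O(t^{2D})$ vertices. So if $L$ is large, then distances between $Ckr$ and $t^2$ contribute $O(1)$ to the expectation. The number of jumps by time $t$ has second moment $O(t^2)$, so distances above $t^2$ also contribute $O(1)$.
\end{proof}

\section{Hitting large sets and mixing}\label{sec:mixing}

In this section we prove Theorem~\ref{thm:profile} and the upper bounds of Theorem~\ref{thm:mixing}. The set $V$ is finite and $K=1+\epsilon$, so that $\kappa-1\leq\epsilon^2/4$. Dividing $m$, $c$ and $c'$ by $m(V)$ does not change the chains, so we may assume that $m=\pi$. We write $f_x=\1_x/\pi(x)$. By reversibility, $P_tf_x$ is the density of $P_t(x,\cdot)$ with respect to $\pi$.

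\begin{proof}[\textbf{Proof of Theorem~\ref{thm:profile}}]
Fix $t>0$ and put $u=P_tf_x$ and $v=P'_tf_x$. Proposition~\ref{prop:key} with $W=V$ gives
\[
\sum_y\pi(y)v(y)^{1+a}u(y)^{-b}\leq\pi(x)^{-(a-b)}\leq e^{(a-b)H}.
\]
Both sides tend to $1$ as $a\to0$, and $b=a/\kappa+O(a^2)$. Comparing the terms of first order in $a$ and multiplying by $\kappa$, we get
\[
\sum_y\pi(y)v(y)\log\frac{v(y)}{u(y)}+(\kappa-1)\sum_y\pi(y)v(y)\log v(y)\leq(\kappa-1)H.
\]
The second sum is nonnegative. So the relative entropy of $P'_t(x,\cdot)$ with respect to $P_t(x,\cdot)$ is at most $\epsilon^2H/4$, and Pinsker's inequality finishes the proof.
\end{proof}

From now on $\epsilon\leq1$. Let $\tau_A$ be the hitting time of a set $A$, and define
\[
\thit(\alpha)=\max_{x,\,A:\,\pi(A)\geq\alpha}\E_x[\tau_A].
\]
We use the following theorem of Peres and Sousi~\cite{PS}, which was proved independently by Oliveira~\cite{Oliveira}. For every $\alpha\in(0,1/2)$ there is a constant $C_\alpha$ so that every finite irreducible reversible chain satisfies
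\begin{align}\label{eq:PS}
C_\alpha^{-1}\thit(\alpha)\leq\tmix\leq C_\alpha\thit(\alpha).
\end{align}
This holds in continuous time, and also in discrete time with $\tmix$ replaced by the mixing time $\tl$ of the lazy chain.

\begin{lemma}\label{lem:hit}
For every nonempty $A\subseteq V$,
\[
\max_x\E'_x[\tau_A]\leq4(4+\epsilon^2H)\max_x\E_x[\tau_A].
\]
\end{lemma}

\begin{proof}[\textbf{Proof}]
We apply Proposition~\ref{prop:key} with $W=V\setminus A$, $f=f_x$ and $a=1$. In this case $b=2K/(K^2+1)$, so $b\geq4/5$ and $1-b\leq\epsilon^2/2$. The functions $u=P_t^Wf_x$ and $v=P'^{\,W}_tf_x$ have total masses $\P_x(\tau_A>t)$ and $\P'_x(\tau_A>t)$. By the Cauchy--Schwarz and Jensen inequalities,
\[
\P'_x(\tau_A>t)^2\leq\langle v^2u^{-b},\1_W\rangle\,\langle u^b,1\rangle\leq e^{\epsilon^2H/2}\,\P_x(\tau_A>t)^{4/5}.
\]
Let $T=\max_x\E_x[\tau_A]$. By Markov's inequality and the Markov property, $\P_x(\tau_A>2jT)\leq2^{-j}$ for every integer $j$. With $j=\lceil3+\epsilon^2H\rceil$ we obtain $\P'_x(\tau_A>2jT)\leq1/2$ for all $x$. Hence $\max_x\E'_x[\tau_A]\leq4jT$.
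\end{proof}

\begin{proof}[\textbf{Proof of \eqref{eq:tv}}]
The two chains have the same stationary distribution, so they have the same large sets. Combine Lemma~\ref{lem:hit} with \eqref{eq:PS} for $\alpha=1/4$.
\end{proof}

\begin{remark}
The same bound holds for the lazy discrete time walks that move with probabilities proportional to $c$ and to $c'$, although their stationary distributions differ. Indeed, for $m(x)=\sum_yc(x,y)$ the continuous and discrete time walks have the same expected hitting times. Replacing $m(x)$ by $\sum_yc'(x,y)$ changes expected hitting times by a factor of at most $2$, and stationary probabilities by a factor of at most $4$. Lemma~\ref{lem:hit}, together with \eqref{eq:PS} for $\alpha=1/4$ and $\alpha=1/16$, gives $\tl'\leq C(1+\epsilon^2H)\tl$.
\end{remark}

For the uniform mixing time we need two standard facts about reversible chains in continuous time; see \cite[Chapters~4, 12 and~20]{LP}. First,
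\begin{align}\label{eq:l2}
\max_{x,y}\Big|\frac{P_{2t}(x,y)}{\pi(y)}-1\Big|=\max_x\frac{P_{2t}(x,x)}{\pi(x)}-1=\max_x\|P_tf_x-1\|_{L^2(\pi)}^2.
\end{align}
Second, the inverse $\trel$ of the spectral gap satisfies $\trel\log2\leq\tmix\leq\tunif$. Comparing the Dirichlet forms gives $\trel'\leq2\trel\leq3\tunif$.

\begin{proof}[\textbf{Proof of \eqref{eq:unif}}]
Let $T=\tunif$ and $\eta=\epsilon^2/2\leq1/2$. For a probability density $f$ and $a\geq0$ put $M_a(f)=\langle f^{1+a},1\rangle$. This function of $a$ is convex with nonnegative derivative at $0$, so it is nondecreasing. For $0<a\leq1$, \eqref{eq:b} gives
\[
a-b=\frac{(\kappa-1)a(1+a)}{\kappa+(\kappa-1)a}\leq\eta a.
\]
Since $P_Tf\leq2$, Proposition~\ref{prop:key} with $W=V$ gives
\[
M_a(P'_Tf)\leq2^bM_{a-b}(f)\leq2^aM_{\eta a}(f).
\]
We iterate this inequality $k$ times, starting from $a=1$, and obtain
\[
M_1(P'_{kT}f_x)\leq2^{1+\eta+\dots+\eta^{k-1}}M_{\eta^k}(f_x)\leq4\exp(\eta^kH).
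\]
Take $k=\lceil\log(1+H)/\log(1/\eta)\rceil$, so that the right side is at most $4e$. After a further time $2\trel'$, the squared $L^2(\pi)$ distance to $1$ is at most $4e\cdot e^{-4}<1/2$. By \eqref{eq:l2},
\[
\tunif'\leq2(kT+2\trel')\leq2(k+6)T.
\]
Since $1/\eta\geq2/\epsilon$, this proves \eqref{eq:unif}.
\end{proof}

\section{Examples and Questions}\label{sec:examples}

We now show that both bounds of Theorem~\ref{thm:mixing} are attained. As in all earlier examples, we exploit the instability of harmonic measure on a tree, which goes back to Lyons~\cite{Lyons} and Benjamini~\cite{Benjamini}. The use of traps follows \cite{DP,HP}, and the use of a sequence of stages follows \cite{Hermon,HK}.

We identify the rooted binary tree with the finite words in the letters $\mathsf L$ and $\mathsf R$. For the walk stopped on reaching depth $n$, we call the word where it stops the \textbf{exit word}. A walk started at the root visits every prefix of its exit word.

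\begin{claim}\label{cl:tree}
Let $\epsilon\in(0,1]$. Suppose that every word has one preferred child, joined to it with conductance $1+\epsilon$, while the other child is joined with conductance $1$. Start the walk at the root. Given the first $i$ letters of the exit word, the next letter is the preferred one with a probability that depends only on $i$ and is at least $1/2+\epsilon/16$.
\end{claim}

\begin{proof}[\textbf{Proof}]
The law of the exit word is given by the unit current flow from the root to depth $n$. The subtrees rooted at depth $i+1$ are isomorphic as networks, so they have the same resistance $\rho$ to depth $n$. Comparison with unit conductances gives $\rho\leq1$. The proportion of the current that goes to the preferred child is
\[
\frac{1+\rho}{1+(1+\epsilon)^{-1}+2\rho}\geq\frac12+\frac{\epsilon}{16}.\qedhere
\]
\end{proof}

\begin{example}\label{ex:tv}
{Optimality of \eqref{eq:tv}.}
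\newline
Let $\epsilon\in(0,1]$, $\gamma=\epsilon/16$ and $k\geq\epsilon^{-2}$. Take the binary tree of depth $k$ with unit conductances, and identify all words of length $k$ to a single vertex $o$. For a word $x$ let $Z(x)$ be the number of letters $\mathsf L$ in $x$, minus the number of letters $\mathsf R$, minus $\gamma|x|$. A word $x\neq o$ is a \textbf{trap} if $|Z(x)|\leq2$. We give mass $k$ to the traps, mass $1$ to the other words and mass $9k2^k$ to $o$. Then $\pi(o)\geq0.9$ and $H\asymp k$.

For any choice of conductances we have
\begin{align}\label{eq:hub}
\tfrac12\max_x\E_x[\tau_o]\leq\tmix\leq10\max_x\E_x[\tau_o].
\end{align}
The first inequality holds because $\P_x(\tau_o\leq\tmix)\geq0.9-\frac14$ for all $x$. The second holds because $P_s(o,o)\geq\pi(o)$ for all $s$, so that $P_t(x,o)\geq0.9\,\P_x(\tau_o\leq t)$.

We first bound $\tmix$. Let $m(y)\Gamma(x,y)$ be the expected time spent at $y$ before $\tau_o$, starting from $x$. The function $\Gamma$ is symmetric and $\Gamma(z,z)\leq1$. The walk hits an ancestor at distance $i$ before $\tau_o$ with probability at most $2^{-i}$. Applying this twice at the last common ancestor of $x$ and $y$ gives $\Gamma(x,y)\leq2^{-d(x,y)}$, where $d$ is the distance in the tree. Summing over the possible common ancestors, we get
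\[
\E_x[\tau_o]\leq2\max_z\sum_{y\succeq z}2^{-d(z,y)}m(y)\leq2(k+kN),
\]
where $y\succeq z$ means that $y\neq o$ extends $z$. Here $N$ is the largest expected number of visits to $[-2,2]$ by a random walk $(S_i)$ whose steps are $1-\gamma$ and $-1-\gamma$ with equal probability. From any point of $[-2,2]$, five negative steps bring this walk below $-3$. Since $e^{\gamma S_i}$ is a supermartingale, it then never returns with probability at least $1-e^{-\gamma}$. Hence $N\lesssim1/\gamma$, and $\tmix\lesssim k/\gamma$.

Now perturb the network as in Claim~\ref{cl:tree}. The preferred letter after $x$ is $\mathsf L$ if $Z(x)<0$ and $\mathsf R$ otherwise. Let $y_0,\dots,y_k$ be the prefixes of the exit word. Given $y_i$, the expected increment of $|Z|$ is at most $-\gamma$ if $y_i$ is not a trap, and it is at most $2$ if $y_i$ is a trap. So the expected number $N'$ of traps among $y_0,\dots,y_{k-1}$ satisfies
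\[
0\leq\E'|Z(y_k)|\leq2N'-\gamma(k-N'),
\]
which gives $N'\geq\gamma k/3$. The mean holding time at a trap is at least $k/5$. By \eqref{eq:hub} we get $\tmix'\gtrsim\gamma k^2$, and hence
\[
\tmix'/\tmix\gtrsim\gamma^2k\asymp1+\epsilon^2H.
\]
\end{example}

\begin{example}\label{ex:unif}
{Optimality of \eqref{eq:unif}.}
\newline
Let $\epsilon\in(0,1]$ and $M\geq1$. Let $B=\lceil B_0/\epsilon^2\rceil$, where $B_0$ is a large universal constant, and put
\[
n_j=B^{M+1-j},\qquad w_1=1,\qquad w_{j+1}=4^{n_j}w_j\qquad(1\leq j\leq M).
\]
The network has $M$ stages and an additional vertex $o$. Stage $j$ consists of the words of length less than $n_j$, and we denote its root by $r_j$. Each of these words has mass $w_j/n_j$ and is joined to its two children with conductance $w_j$. A child of length $n_j$ is \textbf{good} if it has at least $(\frac12+\frac\epsilon{32})n_j$ letters $\mathsf L$. It is identified with $r_{j+1}$ if it is good and $j<M$, and with $o$ otherwise. Finally $m(o)=w_{M+1}$. Then $\pi(o)\geq0.9$, every vertex of stage $j$ has stationary probability $\pi_j\geq e^{-4n_j}$, and $H\asymp B^M$. The perturbation multiplies by $1+\epsilon$ the conductance of every edge leading to an $\mathsf L$ child.

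Call a jump from $r_{j+1}$ into stage $j$ \textbf{backward}. In both networks, the edges from $r_{j+1}$ to stage $j$ have total conductance at most $2^{1-n_j}w_{j+1}$, while the effective conductance from $r_{j+1}$ to the bottom of its own stage is at least $w_{j+1}$. So from any vertex of stage $j+1$, the walk leaves this stage by a backward jump with probability at most $2^{1-n_j}$. Until such a jump occurs, it can be coupled with the walk in which backward jumps are suppressed.

We first consider the unperturbed network, with backward jumps suppressed. In stage $j$ the depth increases at rate $2n_j$ and, except at the root, decreases at rate $n_j$. Hence $2^{-|X_s|/2}e^{n_js/6}$ is a supermartingale until the walk leaves the stage. It follows that the walk stays there for longer than $40$ with probability at most $e^{-6n_j}$. Also, starting from $r_j$ the exit word is uniform, so by Hoeffding's inequality it is good with probability at most $e^{-\epsilon^2n_j/512}$.

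Let $\sigma_k$ be the exit time from the union of the stages $1,\dots,k$, and start the walk in a stage $j\leq k$. If $\sigma_k>80$, then one of the following happens:
\begin{itemize}
\item the walk leaves stage $i$ by a backward jump, for some $i\in\{j,j+1\}$ with $i\leq k$;
\item it stays in such a stage $i$ for longer than $40$;
\item $j+1<k$ and its exit word from stage $j+1$ is good.
\end{itemize}
Since $n_{k-1}=Bn_k$, each of these at most five events has probability at most $e^{-6n_k}$ when $B_0$ is large. Therefore
\[
\max_z\P_z(\sigma_k>80)\leq5e^{-6n_k}.
\]

We now bound $P_{160}(x,y)/\pi(y)$, using that $P_s(z,y)/\pi(y)\leq1/\pi(z)$ for all $s$ and $z$. By the strong Markov property, the trajectories that visit $o$ contribute at most $1/\pi(o)$. Consider the other trajectories, and let $k$ be the largest stage visited. Those that visit stage $k$ during $[80,160]$ contribute at most $\P_x(\sigma_k>80)/\pi_k$. By time reversal, those that visit it during $[0,80]$ contribute at most $\P_y(\sigma_k>80)/\pi_k$. Hence
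\[
\frac{P_{160}(x,y)}{\pi(y)}\leq\frac{10}9+10\sum_{k=1}^Me^{-2n_k}\leq\frac32,
\]
and \eqref{eq:l2} gives $\tunif\leq160$.

In the perturbed network we start at $r_1$, and again suppress the backward jumps. By Claim~\ref{cl:tree} and Hoeffding's inequality, the exit word from stage $j$ is good with probability at least $1-e^{-\epsilon^2n_j/512}$. The walk makes at least $n_j$ jumps in stage $j$, each at rate at most $5n_j$. By Chebyshev's inequality it spends time at least $1/10$ there with probability at least $1-4/n_j$. So for the actual walk, when $B_0$ is large,
\[
\P'_{r_1}(\tau_o\geq M/10)\geq1-\sum_{j=1}^M\Big(2^{1-n_j}+e^{-\epsilon^2n_j/512}+\frac4{n_j}\Big)\geq\frac12.
\]
Since $\pi(o)\geq0.9$, this gives $\tunif'\geq\tmix'\geq M/10$. As $\log(1+H)\asymp M\log(2/\epsilon)$, we conclude that
\[
\tunif'/\tunif\gtrsim1+\frac{\log(1+H)}{\log(2/\epsilon)}.
\]
This completes the proof of Theorem~\ref{thm:mixing}.
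\end{example}

\begin{remark}\label{rem:nolinear}
There is no universal $C$ such that $q'_t(x,y)\leq C\max_{t/C\leq s\leq Ct}q_s(x,y)$ for all $2$-perturbations. Such a bound would give $P'_t(x,y)/\pi(y)\leq3C/2$ at time $t=C\tunif$. The last step in the proof of \eqref{eq:unif} would then give $\tunif'\lesssim\tunif$, contradicting Example~\ref{ex:unif}.
\end{remark}

\begin{example}
{Comparable Dirichlet forms are not enough.}
\newline
On the $3$-regular tree, add an edge between two vertices $x$ and $y$ at distance $n$. Since the tree has a spectral gap, the Dirichlet form of every finitely supported function changes by a factor bounded independently of $n$. However $p_1(x,y)\to0$ as $n\to\infty$, while $p'_1(x,y)$ stays bounded below. Thus Theorem~\ref{thm:power} needs the comparison to hold edge by edge, and Theorem~\ref{thm:rough} needs the new edges to have bounded length.
\end{example}

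\begin{question}
The networks in Examples~\ref{ex:tv} and~\ref{ex:unif} are weighted. Are both bounds of Theorem~\ref{thm:mixing} attained, for the whole range of $\epsilon$, by perturbations of unweighted graphs of bounded degree?
\end{question}

\begin{question}
For which non-reversible chains does an analogue of Theorem~\ref{thm:power} hold? It fails for the biased walk on the integers, compared with the symmetric one. Does it hold when the stationary flow is a sum of flows along cycles of bounded length?
\end{question}

\begin{thebibliography}{99}

\bibitem{BB} M.~T. Barlow and R.~F. Bass. Stability of parabolic Harnack inequalities. \emph{Trans. Amer. Math. Soc.} 356 (2004), 1501--1533.

\bibitem{Benjamini} I. Benjamini. Instability of the Liouville property for quasi-isometric graphs and manifolds of polynomial volume growth. \emph{J. Theoret. Probab.} 4 (1991), 631--637.

\bibitem{BRS} V.~I. Bogachev, M. R\"ockner and S.~V. Shaposhnikov. Distances between transition probabilities of diffusions and applications to nonlinear Fokker--Planck--Kolmogorov equations. \emph{J. Funct. Anal.} 271 (2016), 1262--1300.

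\bibitem{CD} A. Carbonaro and O. Dragi\v{c}evi\'c. Convexity of power functions and bilinear embedding for divergence-form operators with complex coefficients. \emph{J. Eur. Math. Soc.} 22 (2020), 3175--3221.

\bibitem{CKS} E.~A. Carlen, S. Kusuoka and D.~W. Stroock. Upper bounds for symmetric Markov transition functions. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 23 (1987), 245--287.

\bibitem{CGP} Y. Chen, T.~T. Georgiou and M. Pavon. On the relation between optimal transport and Schr\"odinger bridges: a stochastic control viewpoint. \emph{J. Optim. Theory Appl.} 169 (2016), 671--691.

\bibitem{Delmotte} T. Delmotte. Parabolic Harnack inequality and estimates of Markov chains on graphs. \emph{Rev. Mat. Iberoamericana} 15 (1999), 181--232.

\bibitem{DSC} P. Diaconis and L. Saloff-Coste. Logarithmic Sobolev inequalities for finite Markov chains. \emph{Ann. Appl. Probab.} 6 (1996), 695--750.

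\bibitem{DP} J. Ding and Y. Peres. Sensitivity of mixing times. \emph{Electron. Commun. Probab.} 18 (2013), no.~88.

\bibitem{GLR} I. Gentil, C. L\'eonard and L. Ripani. About the analogy between optimal transport and minimal entropy. \emph{Ann. Fac. Sci. Toulouse Math.} 26 (2017), 569--600.

\bibitem{Hermon} J. Hermon. On sensitivity of uniform mixing times. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 54 (2018), 234--248.

\bibitem{HK} J. Hermon and G. Kozma. Sensitivity of mixing times of Cayley graphs. arXiv:2008.07517.

\bibitem{HP} J. Hermon and Y. Peres. On sensitivity of mixing times and cutoff. \emph{Electron. J. Probab.} 23 (2018), no.~25.

\bibitem{Kanai} M. Kanai. Rough isometries, and combinatorial approximations of geometries of non-compact Riemannian manifolds. \emph{J. Math. Soc. Japan} 37 (1985), 391--413.

\bibitem{LP} D.~A. Levin and Y. Peres. \emph{Markov chains and mixing times}. Second edition, with contributions by E.~L. Wilmer. American Mathematical Society, 2017.

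\bibitem{Lyons} T. Lyons. Instability of the Liouville property for quasi-isometric Riemannian manifolds and reversible Markov chains. \emph{J. Differential Geom.} 26 (1987), 33--66.

\bibitem{MPR} A. Mielke, M.~A. Peletier and D.~R.~M. Renger. On the relation between gradient flows and the large-deviation principle, with applications to Markov chains and diffusion. \emph{Potential Anal.} 41 (2014), 1293--1327.

\bibitem{Mitrophanov} A.~Yu. Mitrophanov. Stability and exponential convergence of continuous-time Markov chains. \emph{J. Appl. Probab.} 40 (2003), 970--979.

\bibitem{Oliveira} R.~I. Oliveira. Mixing and hitting times for finite Markov chains. \emph{Electron. J. Probab.} 17 (2012), no.~70.

\bibitem{PS} Y. Peres and P. Sousi. Mixing times are hitting times of large sets. \emph{J. Theoret. Probab.} 28 (2015), 488--519.

\bibitem{PSC} C. Pittet and L. Saloff-Coste. On the stability of the behavior of random walks on groups. \emph{J. Geom. Anal.} 10 (2000), 713--737.

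\bibitem{Saglam} M. Sa\u{g}lam. Near log-convexity of measured heat in (discrete) time and consequences. In \emph{Proc. 59th IEEE Symposium on Foundations of Computer Science} (2018), 967--978.

\bibitem{VSC} N.~Th. Varopoulos, L. Saloff-Coste and T. Coulhon. \emph{Analysis and geometry on groups}. Cambridge University Press, 1992.

\end{thebibliography}

\end{document}
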